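\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}

\title{Irrationality of $p$-adic Hecke $L$-values of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cp}{\mathbb{C}_p}
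\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frmm}{\mathfrak{m}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frqq}{\mathfrak{q}}
\newcommand{\frL}{\mathfrak{L}}
\newcommand{\ep}{e^{(\mathfrak{p})}}
\newcommand{\Xip}{\Xi^{(\mathfrak{p})}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study $p$-adic Hecke $L$-functions of imaginary quadratic fields outside their range of interpolation, for an arbitrary prime $p$. For every Hecke character whose infinity type lies in the range of Beilinson's conjecture, we prove that the $p$-adic $L$-value is irrational for all but finitely many twists along any split prime $\Z_\ell$-extension. The proof rests on an independence theorem for $p$-adic elliptic polylogarithms: at torsion points of large local degree their values satisfy no algebraic relation of bounded degree.
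\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A $p$-adic $L$-function is built from algebraic numbers, namely the critical $L$-values divided by their periods. Its values at non-critical points are expected to be of a different nature. The $p$-adic Beilinson conjecture expresses them as regulators, and so they should be transcendental even after division by the $p$-adic periods.

What is known in this direction concerns mostly the field $\Q$. Calegari \cite{Cal} proved the irrationality of $\zeta_2(3)$ and $\zeta_3(3)$. Beukers \cite{Beu}, Bel \cite{Bel} and Kawashima--Po\"els \cite{KP} treated $p$-adic Hurwitz zeta values by Pad\'e approximation. Sprang \cite{Spr} and Lai--Sprang \cite{LS} showed that infinitely many Kubota--Leopoldt values are irrational, without being able to say which ones.

The next case is that of an imaginary quadratic field $K$. Here the $p$-adic $L$-functions go back to Katz \cite{Katz} for split $p$. For non-split $p$ they are obtained from the Fourier theory of Schneider--Teitelbaum \cite{ST}, and Kings--Sprang \cite{KS} have recently extended this construction to totally imaginary fields. At characters of finite order the values are linear forms in $p$-adic logarithms, so that Brumer's theorem \cite{Bru} applies. At the other non-critical characters they are elliptic polylogarithms \cite{BKT}, and we know of no published irrationality result for them.

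Let $p$ be any prime, split, inert or ramified in $K$. We say that a Hecke character $\chi$ has type $(\alpha,\beta)$ if $\chi((\lambda))=\lambda^{-\alpha}\overline{\lambda}{}^{\beta}$ for $\lambda\equiv1$ modulo the conductor. The types with $\alpha\geq1$ and $\beta\geq0$ are critical. We are interested in the range
\[
\alpha\leq0\leq\beta .
\]
These are exactly the types for which the $\Gamma$-factor of $L(\chi,s)$ has a pole at $s=0$. They account for the $L$-functions of CM elliptic curves and of ray class characters at all integers $s\leq0$. We write $\cL_p(\chi)\in\Qbar_p$ for the $p$-adic $L$-value divided by its $p$-adic period. It is a limit of normalized critical values, see Definition \ref{def:Lp}.

Let $\ell=\frl\overline{\frl}$ be a prime which splits in $K$, and let $K_\infty/K$ be the $\Z_\ell$-extension unramified outside $\frl$. For a finite order character $\xi$ of $\Gal(K_\infty/K)$ let $\frg(\xi)$ be a non-zero Lagrange resolvent, the analogue of the Gauss sum. If $\chi$ is critical, there is a number field $F$ such that $\cL_p(\chi\xi)/\frg(\xi)\in F(\mu_{\ell^\infty})$ for all $\xi$. We show that the non-critical values behave in the opposite way.

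\begin{maintheorem}[see Theorem \ref{thm:main}]
Let $\chi$ be of type $(\alpha,\beta)$ with $\alpha\leq0\leq\beta$, and let $F$ be any number field. Then
\[
\frac{\cL_p(\chi\xi)}{\frg(\xi)}\notin F(\mu_{\ell^\infty})
\]
for all but finitely many $\xi$. If $\ell=p$, then even $\cL_p(\chi\xi)\notin F\cdot K(p^\infty)$ for all but finitely many $\xi$.
\end{maintheorem}

Here $K(p^\infty)$ is the union of the ray class fields of $p$-power conductor. In particular, almost all of these $L$-values are non-zero. If $p$ does not split, Theorem A does not cover twists of $p$-power conductor. For these we find an irrational value at every large level. Let $\frp$ be the prime of $K$ determined by the chosen embedding into $\Cp$.

\begin{maintheorem}[see Theorem \ref{thm:levels}]
Let $\chi$ and $F$ be as above. For every sufficiently large $n$ there is a ray class character $\xi$ of conductor $\frp^n$ with $\cL_p(\chi\xi)\notin F\cdot K(p^\infty)$.
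\end{maintheorem}

The $L$-values are linear combinations of $p$-adic Eisenstein--Kronecker numbers $\ep_{-a,b}(u)$, attached to torsion points $u$ of an elliptic curve $E$ with complex multiplication. In the first part of the paper we prove a general independence theorem for these numbers, Theorem \ref{thm:independence}. The following is a special case.

\begin{maintheorem}[see Corollary \ref{cor:polylog}]
Fix integers $M,k,d\geq1$ and a number field $F$. For all but finitely many $u\in E[Mp^\infty]$ with non-zero reduction, the numbers
\[
\ep_{-a,b}(u),\qquad 1\leq a\leq k,\quad 0\leq b\leq k,
\]
satisfy no non-trivial polynomial relation of degree $\leq d$ over $F\cdot K(p^\infty)$.
\end{maintheorem}

The numbers $\ep_{-a,b}(u)$ are values of overconvergent functions on $E$, which for class number one and unramified $p\geq5$ are those of Bannai--Kobayashi--Tsuji \cite{BKT}. The idea of using overconvergence to prove irrationality is Calegari's \cite{Cal}. In our situation the functions converge only slightly beyond the complement of a residue disc, and this is of no use at a single point. But a relation at $u$ gives a relation at each of its $X$ local Galois conjugates. In Siegel's method \cite{Shi,Bom} the $p$-adic gain from these points is proportional to $X$. The cost in height is only $\log X$, because the points are torsion.

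To pass to a single $L$-value we average over the Galois conjugates of $\xi$, as in the work of Ferrero--Washington \cite{FW}, Sinnott \cite{Sin} and Lamplugh \cite{Lam}. This leaves a sum over boundedly many points $\eta u$, where the $\eta$ are algebraic $\ell$-adic units. After a change of $u$ we replace the $\eta$ by endomorphisms of degree $O(X^{1-\delta})$ for some $\delta>0$. The independence theorem has just enough room for this.

We should say what is not proved. We obtain irrationality over the indicated infinite fields, not transcendence. The last step needs a tower whose ray class groups have rank one, so cyclotomic twists are not covered. The method also does not reach the totally imaginary fields of higher degree considered in \cite{KS}.

\part{Values of $p$-adic elliptic polylogarithms}

We construct the overconvergent functions for every $K$ and every $p$, and prove that their values at suitable torsion points are independent.

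\section{Eisenstein--Kronecker numbers}

We view $\Qbar$ as a subfield of $\C$ and, through a fixed embedding, of $\Cp$. We normalize $|p|=p^{-1}$. For a number field $F$ we write $F_p$ for its closure in $\Cp$ and put
\[
G_F:=\Gal(\Qbar/F),\qquad G_{F_p}:=\Gal(\Qbar_p/F_p)\subset G_F,\qquad g(F):=\frac{[F:\Q]}{[F_p:\Q_p]}.
\]
Let $K$ be an imaginary quadratic field, $\frp$ the prime of $K$ given by $K\subset\Cp$, and $q:=\Nm\frp$.

Fix an elliptic curve $E$ with $E(\C)\cong\C/\sO_K$. It has potentially good reduction everywhere. We can therefore fix a Weierstrass equation in coordinates $x,y$ whose coefficients are algebraic integers and whose discriminant is a unit. Let $\omega=dz$ be its invariant differential, $\partial=d/dz$, and $\Lambda=\Omega\sO_K$ the period lattice. We let $\sO_K$ act so that $[\gamma]^*\omega=\gamma\omega$. The area of $\C/\Lambda$ is $\pi A$ with $A=|\Omega|^2\sqrt{|d_K|}/2\pi$.

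Let $\sigma,\zeta,\wp$ be the Weierstrass functions of $\Lambda$. There is a unique constant $s_2$ such that
\[
\cE(z):=\zeta(z)-s_2z-\overline{z}/A
\]
is $\Lambda$-periodic, and $s_2$ is algebraic \cite[II.3]{dS}. We put $\vartheta:=-\wp-s_2$. The forms $\omega$ and $\vartheta\omega$ give a basis of $H^1_{\mathrm{dR}}(E)$.

\begin{notation}
A number field is called \emph{admissible} if it contains $K$, the coefficients of the Weierstrass equation, $s_2$, and the coordinates of the points of $E[\frp]$. In this part $F$ denotes an admissible field.
\end{notation}

\begin{lemma}\label{lem:E1}
For a torsion point $u\neq0$ the number $\cE(u)$ is algebraic, and $u\mapsto\cE(u)$ is $G_F$-equivariant. For $\tau\in E[\frp]$ the function $\epsilon_\tau(z):=\cE(z+\tau)-\cE(z)$ lies in $F(E)$.
\end{lemma}

\begin{proof}
The function $\cE((N+1)z)-(N+1)\cE(z)$ is meromorphic and odd, and its derivative lies in $F(E)$. Hence it lies in $F(E)$. Its value at a non-zero $u\in E[N]$ is $-N\cE(u)$, which gives the first claim. The function $\epsilon_\tau$ is meromorphic, and its values at torsion points are algebraic and $G_F$-equivariant. So it is defined over $F$.
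\end{proof}

For $a,b\geq0$ and $u\notin\Lambda$ the Eisenstein--Kronecker numbers are defined by analytic continuation:
\begin{equation}\label{eq:EK}
e_{a,b}(u):=\frac{(-1)^{a+b}\,a!}{b!\,A^b}\sum_{\lambda\in u+\Lambda}\frac{\overline{\lambda}{}^{b}}{\lambda^{a+1}|\lambda|^{2s}}\bigg|_{s=0}.
\end{equation}
We consider the Laurent series in $w$ and the connection
\[
\Xi(z,w):=\exp(-w\zeta(z))\frac{\sigma(z+w)}{\sigma(z)\sigma(w)}=w^{-1}+O(w),\qquad\nabla:=\partial+w\vartheta .
\]
The coefficients of $\Xi$ lie in $F[x,y]$ by \cite[\S1.1]{BKT}.

\begin{proposition}[Bannai--Kobayashi]\label{prop:generating}
For a torsion point $u\neq0$ and $a\geq0$ one has
\[
\exp(w\cE(u))\,(\nabla^a\Xi)(u,w)=\delta_{a,0}\,w^{-1}+\sum_{b\geq0}e_{a,b}(u)w^b .
\]
\end{proposition}

\begin{proof}
The Kronecker theta function is $\Theta(z,w)=\exp(w(\zeta(z)-s_2z))\,\Xi(z,w)$. By \cite[Theorem 1]{BK},
\[
\exp(-w\overline{u}/A)\,\Theta(u+z,w)=w^{-1}+\sum_{a,b\geq0}e_{a,b}(u)\frac{z^a}{a!}w^b .
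\]
Differentiate $a$ times with respect to $z$ and put $z=0$.
\end{proof}

\section{$p$-adic Eisenstein--Kronecker numbers}

Let $\widehat{E}\subset E(\Cp)$ be the residue disc of the origin and $U$ its complement. We identify a point of $\widehat{E}$ with its parameter $T=-x/y$. Sums of points always refer to the group law of $E$. The torsion subgroup of $\widehat{E}$ is $E[\frp^\infty]$.

Fix $R\in p^{\Q}$ with $1<R<|x(\tau)|$ for all non-zero $\tau\in E[\frp]$, and put
\[
W:=\{|x|\leq R\}\supset U .
\]
This is a connected affinoid. Its complement $B$ is an open disc and a subgroup containing $E[\frp]$, and $W$ is stable under translation by $B$. Termwise integration in $T$ defines an analytic function
\[
J(z,T):=\int_0^T\vartheta(z+T')\,\omega(T')
\]
on $W\times B$. It satisfies
\begin{equation}\label{eq:J}
\partial_zJ(z,T)=\vartheta(z+T)-\vartheta(z),\qquad J(z,T+T')=J(z,T)+J(z+T,T').
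\end{equation}
For $f\in\cO(W)((w))$ and $T\in B$ we put
\[
(\cT_Tf)(z):=\exp(wJ(z,T))\,f(z+T).
\]
By \eqref{eq:J} this is an action of the group $B$, and $\partial_T\cT_T=\cT_T\nabla=\nabla\cT_T$. Define
\[
\Pi:=\frac1q\sum_{\tau\in E[\frp]}\cT_\tau,\qquad If:=\frac1q\sum_{\tau\in E[\frp]}\int_0^\tau\cT_Tf\;\omega(T).
\]
These operators are defined over $F_p$, preserve $\cO(W)[[w]]$, and commute with each other and with $\nabla$. Moreover $\Pi$ is a projector and $\nabla I=\Pi-1$. Hence \emph{$\nabla$ is invertible on $\ker\Pi$}, with inverse $-I$.

\begin{lemma}\label{lem:J}
For $\tau\in E[\frp]$ one has $J(z,\tau)=\epsilon_\tau(z)$.
\end{lemma}

\begin{proof}
Both sides have the same derivative, so they differ by a constant $c(\tau)$. Both satisfy the cocycle relation in \eqref{eq:J}. Thus $c$ is a homomorphism from a finite group to $\Cp$, and $c=0$.
\end{proof}

It follows that $\Xip:=(1-\Pi)\Xi$ has no term in $w^{-1}$. Its coefficients lie in $F(E)$ and are regular outside $E[\frp]$.

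\begin{definition}
For $a\in\Z$ and $b\geq0$ we define $D_{a,b}\in\cO(W)$ and, for a torsion point $u\in U$, the \emph{$p$-adic Eisenstein--Kronecker numbers} $\ep_{a,b}(u)$ by
\[
\sum_{b\geq0}D_{a,b}\,w^b:=\nabla^{-a}\Xip,\qquad\sum_{b\geq0}\ep_{a,b}(u)\,w^b:=\exp(w\cE(u))\,(\nabla^a\Xip)(u,w).
\]
\end{definition}

The functions $D_{a,b}$ are defined over $F_p$. With $D_{a,-1}:=0$ they satisfy
\begin{equation}\label{eq:ODE}
\partial D_{a,b}=D_{a-1,b}-\vartheta D_{a,b-1}.
\end{equation}
One has $D_{0,0}=-q^{-1}\sum_\tau\epsilon_\tau$, so the residue divisor of $D_{0,0}\,\omega$ is
\[
\cD:=(0)-\frac1q\sum_{\tau\in E[\frp]}(\tau).
\]

The formal group of $E$ over $\sO_{\Cp}$ is a Lubin--Tate group for $K_\frp$. We use the Fourier theory of \cite[Theorems 2.3 and 3.6]{ST} in the following form; see also \cite[Theorem C]{KS}. There are an isomorphism $T\mapsto\kappa_T$ from $\widehat{E}$ to the group of locally $K_\frp$-analytic characters of $\sO_\frp$ and a period $\Omega_p\in\Cp^\times$ with $\partial_T\kappa_T(t)=\Omega_pt\,\kappa_T(t)$. Every analytic function on $\widehat{E}$ is of the form $T\mapsto\int\kappa_T\,d\mu$ for a unique locally $K_\frp$-analytic distribution $\mu$ on $\sO_\frp$.

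\begin{proposition}\label{prop:padicEK}
Let $u\in U$ be a torsion point, $a\in\Z$ and $b\geq0$.
\begin{enumerate}
\item If $a\geq0$, then $\ep_{a,b}(u)=e_{a,b}(u)-q^{-1}\sum_{\tau\in E[\frp]}e_{a,b}(u+\tau)$.
\item One has $\sum_{\tau\in E[\frp]}\ep_{a,b}(u+\tau)=0$.
\item One has $\ep_{a,b}(u)\in F_p(u)$, and $\ep_{a,b}$ is $G_{F_p}$-equivariant. For $a\geq0$ it takes algebraic values and is $G_F$-equivariant.
\item If $n$ runs through positive integers tending to $0$ in $\widehat{\Z}$, then $\Omega_p^{-n}\ep_{a+n,b}(u)\to\ep_{a,b}(u)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:J} we have $\exp(w\cE(u))(\cT_\tau f)(u)=\exp(w\cE(u+\tau))f(u+\tau)$. This gives (2) and, with Proposition \ref{prop:generating}, also (1). Statement (3) follows from Lemma \ref{lem:E1}.

For (4) let $f(T)$ be the coefficient of $w^b$ in $\exp(w\cE(u))(\cT_T\nabla^a\Xip)(u)$. Since $u+\widehat{E}\subset U$, it is analytic on all of $\widehat{E}$. Let $\mu$ be the corresponding distribution. We have $\sum_{\tau\in E[\frp]}f(T+\tau)=0$ on $B$, hence on $\widehat{E}$. As $q^{-1}\sum_\tau\kappa_\tau$ is the characteristic function of $\frp\sO_\frp$, the distribution $\mu$ is supported on $\sO_\frp^\times$. Now
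\[
\Omega_p^{-n}\ep_{a+n,b}(u)=\Omega_p^{-n}(\partial^nf)(0)=\int_{\sO_\frp^\times}t^n\,d\mu(t),
\]
and $t^n\to1$ in the space of locally analytic functions on $\sO_\frp^\times$.
\end{proof}

\section{Functional independence}

\begin{definition}
An \emph{affine map} is a map $\phi\colon E\to E$ of the form $\phi(z)=v+\gamma z$, with $v$ a torsion point and $0\neq\gamma\in\sO_K$. It has degree $\Nm\gamma$. Affine maps $\phi_1,\dots,\phi_s$ are \emph{independent} if the divisors $\phi_j^*\cD$ are linearly independent over $\C$.
\end{definition}

Fix independent affine maps $\phi_j(z)=v_j+\gamma_jz$ for $1\leq j\leq s$, and an integer $k\geq1$. Let $\cP$ be the polynomial ring over $\C(E)$ in variables $X_{j,a,b}$ with $1\leq a\leq k$ and $0\leq b\leq k$. Following \eqref{eq:ODE}, we extend $\partial$ to a derivation of $\cP$ by
\[
\partial X_{j,a,b}=\gamma_j\bigl(X_{j,a-1,b}-(\vartheta\circ\phi_j)X_{j,a,b-1}\bigr),
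\]
where $X_{j,0,b}:=D_{0,b}\circ\phi_j$ and $X_{j,a,-1}:=0$. The polynomials of degree $\leq d$ form a differential module $\cP_d$ over $\C(E)$.

Give $X_{j,a,b}$ the weight $a+b$. The derivative of a monomial is a combination of monomials of smaller weight. Hence $\cP_d$ is unipotent, and every non-zero subquotient of $\cP_d$ contains a non-zero horizontal element.

\begin{proposition}\label{prop:socle}
Every non-zero differential submodule of $\cP_d$ contains $1$.
\end{proposition}

\begin{proof}
It suffices to show that a horizontal element of $\cP$ has degree $0$.

We first show that the horizontal elements of $\cQ:=\cP_1/\cP_0$ are the classes of $\sum_jc_jX_{j,1,0}$ with $c_j\in\C$. The module $\cQ$ is a direct sum over $j$, so we fix $j$. The class of $\sum P_{a,b}X_{j,a,b}$ is horizontal if and only if
\[
dP_{a,b}=-P_{a+1,b}\,\phi_j^*\omega+P_{a,b+1}\,\phi_j^*(\vartheta\omega)
\]
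for all $(a,b)$, where terms with indices out of range are zero. Let $m$ be the largest weight of a non-zero $P_{a,b}$. The $P_{a,b}$ of weight $m$ are constant. The forms $\phi_j^*\omega$ and $\phi_j^*(\vartheta\omega)$ are independent in de Rham cohomology. If $m\geq2$, the equations in weight $m-1$ therefore force all these constants to vanish. So $m=1$, as claimed.

Call a differential module \emph{split} if it becomes trivial over the field of meromorphic functions on $\C$. This property passes to sums, duals, tensor products and subquotients. The module $\cQ$ is split. Indeed, the solutions of the homogeneous system $\nabla f_a=f_{a-1}$, $f_0=0$, modulo $w^{k+1}$, are products of $\exp(-w(\zeta(z)-s_2z))$ with polynomials in $z$ and $w$.

Now let $P\in\cP$ be horizontal of degree $m\geq1$. A linear form $l\in\cQ^\vee$ defines a $\C(E)$-linear derivation $\partial_l$ of $\cP$, and $[\partial,\partial_l]=\partial_{\partial l}$. Hence
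\[
(\cQ^\vee)^{\otimes(m-1)}\to\cP_1,\qquad l_1\otimes\dots\otimes l_{m-1}\mapsto\partial_{l_1}\cdots\partial_{l_{m-1}}P
\]
is horizontal. Its image $\cN$ is split and is not contained in $\cP_0$. By the first step, the split module $\cN+\cP_0$ contains some $\sum c_jX_{j,1,0}\neq0$ with $c_j\in\C$. The submodule spanned by this element and $1$ is split as well. This means that $\sum c_j\phi_j^*(D_{0,0}\,\omega)$ has a meromorphic primitive on $\C$. But its residue divisor $\sum c_j\phi_j^*\cD$ is non-zero, a contradiction.
\end{proof}

\section{Local estimates}

We say that a finite family of algebraic numbers has \emph{size} at most $H$ if it has a common denominator in $\Z_{>0}$ which is at most $e^H$, and all complex conjugates of its members have absolute value at most $e^H$. If $\delta\neq0$ lies in a number field $F'$ and has size at most $H$, then clearing the denominator and taking the norm gives Liouville's inequality
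\begin{equation}\label{eq:Liouville}
\log|\delta|\geq-2g(F')H
\end{equation}
for the $p$-adic absolute value.

\begin{lemma}\label{lem:size}
There is a constant $C_0$, depending only on $E$, with the following property. Let $0\neq u\in E[N]$ and $0\neq\gamma\in\sO_K$. Let $f$ be $x$ or $y$, and write $f(u+[\gamma](T))=\sum f_iT^i$. Then $N^{i+3}f_i$ is an algebraic integer, and all conjugates of $f_i$ have absolute value at most $(C_0N\,\Nm\gamma)^{i+3}$.
\end{lemma}

\begin{proof}
Consider a finite place, with absolute value $|\cdot|'$. The series $[\gamma](T)$ has integral coefficients. If $u$ has non-zero reduction, the $f_i$ are therefore integral. Otherwise $u$ is a non-zero root of $[N](T)=NT+\cdots$, so that $|T(u)|'\geq|N|'$. Then $f(u+[\gamma](T))$ is analytic and bounded by $|N|'^{-3}$ on the disc $|T|'<|N|'$.

At an infinite place we obtain one of finitely many complex elliptic curves, and $u$ has distance $\gg1/N$ from the origin. So the function is holomorphic and $O(N^3)$ on a disc of radius $\gg1/(N\,\Nm\gamma)$. In both cases we conclude by Cauchy's inequality.
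\end{proof}

Let $f$ be a rigid analytic function on the complement of finitely many residue discs of $E$. Outside finitely many further residue discs $|f|$ is constant. This constant is the \emph{Gauss norm} $\|f\|$. It is multiplicative and ultrametric, and $\|\partial f\|\leq\|f\|$.

For affine maps $\phi_1,\dots,\phi_s$ we put
\[
U_\phi:=\bigcap_j\phi_j^{-1}(U),\qquad W_\phi:=\bigcap_j\phi_j^{-1}(W),\qquad Y:=\sum_j\deg\phi_j .
\]
The set $U_\phi$ is the complement of finitely many residue discs. The following Schwarz lemma is the place where overconvergence is used.

\begin{lemma}\label{lem:Schwarz}
Let $f\in\cO(W_\phi)$ satisfy $|f|\leq C$ on $W_\phi\setminus U_\phi$. If $f$ has at least $m$ zeros in $U_\phi$, counted with multiplicity, then $\|f\|\leq CR^{-m/(2Y)}$.
\end{lemma}

\begin{proof}
Put $x_j:=x\circ\phi_j$. Choose $c\in\sO_{\Cp}$ whose reduction is not a value of any reduced function $\overline{x}_j$ at the finitely many residue classes outside $U_\phi$. Then $G:=\prod_j(x_j-c)$ has degree $e\leq2Y$. It satisfies $|G|\leq1$ on $U_\phi$, and $|G|\geq\max_j|x_j|>1$ outside $U_\phi$. In particular $\{|G|\leq R\}\subset W_\phi$.

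The norm $f_1(t):=\prod_{G(z)=t}f(z)$ is thus analytic on $|t|\leq R$. It is bounded by $C^e$ on $|t|=R$ and has at least $m$ zeros in $|t|\leq1$. Hence $|f_1|\leq C^eR^{-m}$ on $|t|\leq1$. For $t$ in all but finitely many residue classes of the unit disc one has $|f_1(t)|=\|f\|^e$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:leading}
Let $u\in E[N]$ and let $\Delta\neq0$ be a rational function whose poles in the residue disc of $u$ lie in $E[N]$ and have order at most $m$. Then the first non-zero coefficient $\delta$ of the Laurent series $\Delta(u+T)$ satisfies $|\delta|\leq N^m\|\Delta\|$.
\end{lemma}

\begin{proof}
The series $[N](T)^m\Delta(u+T)$ is analytic on the open unit disc. Letting $|T|\to1$ shows that it is bounded by $\|\Delta\|$. Its first non-zero coefficient is $N^m\delta$, and $|N|\geq1/N$.
\end{proof}

\section{The independence theorem}

\begin{theorem}\label{thm:independence}
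For integers $s,k,d\geq1$ there is a constant $C=C(E,p,s,k,d)$ with the following property. Let $F$ be admissible and $F'/F$ a finite Galois extension. Let $\phi_j(z)=v_j+\gamma_jz$, $1\leq j\leq s$, be independent affine maps with $v_j\in E(F)$, and put $Y=\sum_j\Nm\gamma_j$. Let $u\in E(F')$ be a torsion point in $U_\phi$, and let $N$ be a positive integer which kills $u$, the $v_j$ and $E[\frp]$. Assume that
\[
[F_p(u):F_p]>C\,g(F')\,Y\log(NY).
\]
Then the numbers
\[
\ep_{-a,b}(\phi_j(u)),\qquad1\leq j\leq s,\quad1\leq a\leq k,\quad0\leq b\leq k,
\]
satisfy no non-trivial polynomial relation of degree $\leq d$ over $F'$.
\end{theorem}

\begin{proof}
Assume that there is a relation. Let $Z\subset E(F')\cap U_\phi$ be the $G_{F_p}$-orbit of $u$, and put
\[
X:=\#Z=[F_p(u):F_p],\qquad H:=\log(NY)\geq\log2 .
\]
We use a parameter $n$, which is taken large in terms of all the data, including the relation. The constants in $O(\cdot)$ depend only on $E,p,s,k,d$.

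\emph{Step 1: The differential system.} Let $\mathbf{m}=(m_0,\dots,m_r)^t$ be the monomials in $\cP_d$, ordered by weight, with $m_0=1$. Then $\partial\mathbf{m}=\cA\mathbf{m}$ for a strictly triangular matrix $\cA$. Its entries are fixed integral combinations of the functions
\[
\gamma_j,\qquad\gamma_j\,\vartheta\circ\phi_j,\qquad\gamma_j\,D_{0,b}\circ\phi_j .
\]
They lie in $F(E)$, are regular on $U_\phi$, and have Gauss norm $O(1)$. Substituting $D_{a,b}\circ\phi_j$ for $X_{j,a,b}$ turns $\mathbf{m}$ into a vector $\mathbf{G}$ of analytic functions on $W_\phi$. It is defined over $F_p$, is bounded by $O(1)$, and satisfies $\partial\mathbf{G}=\cA\mathbf{G}$. For $z\in Z$ we get
\[
\mathbf{G}(z+T)=\Phi_z(T)\,\mathbf{G}(z),
\]
where $\Phi_z$ is the formal fundamental matrix at $z$ with $\Phi_z(0)=1$. It has entries in $F'[[T]]$ and is a sum of iterated integrals of $\cA(z+T)\,\omega(T)$ of length at most $r$.

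The numbers $\ep_{-a,b}(\phi_j(u))$ and $D_{a,b}(\phi_j(u))$ differ by an invertible linear substitution over $F'$, because $\cE(\phi_j(u))\in F'$. So the relation says that $\mathbf{G}(u)$ lies in a hyperplane defined over $F'$. Applying $G_{F_p}$, we find for every $z\in Z$ a subspace $V_z\subset F'^{\,r+1}$ of dimension $r$ with $\mathbf{G}(z)\in V_z\otimes_{F'}\Cp$. We fix a basis of each $V_z$.

\emph{Step 2: Sizes.} For $i\geq2$ let $\psi_i$ be the monomial $x^a$ or $x^ay$ with a pole of order $i$ at the origin. The functions
\begin{equation}\label{eq:basis}
\psi_i(\,\cdot-z'),\qquad z'\in Z,\quad2\leq i\leq2rn,
\end{equation}
are linearly independent. We claim that the first $O(n)$ Laurent coefficients of these functions, of $\cA$ and of $\Phi_z$, at all points $z\in Z$, form a family of size $O(nH)$.

The series $T^2x(T)$, $T^3y(T)$ and $(\omega/dT)^{\pm1}$ are fixed, have integral coefficients, and converge near $0$ at every infinite place. The expansion of \eqref{eq:basis} at $z$ is a power of $T$ times a product of $O(n)$ series, each of this kind or as in Lemma \ref{lem:size}. Its first $O(n)$ coefficients thus have denominator $N^{O(n)}$ and conjugates bounded by $e^{O(nH)}$.

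The ring of functions regular outside $E[\frp]$ is generated by the $x(\cdot+\tau)$ and $y(\cdot+\tau)$ with $\tau\in E[\frp]$, since $E\setminus E[\frp]$ is the intersection of the affine curves $E\setminus\{\tau\}$. So $\vartheta$ and the $D_{0,b}$ are fixed polynomials in these functions. The points $\phi_j(z)+\tau$ are non-zero and killed by $N$, and Lemma \ref{lem:size} gives the claim for $\cA$. Finally, each integration multiplies the common denominator by the least common multiple of the first $O(n)$ integers, which is $e^{O(n)}$. This gives the claim for $\Phi_z$.

\emph{Step 3: The auxiliary function.} We look for a row vector $P=(P_0,\dots,P_r)\neq0$, whose entries are combinations of the functions \eqref{eq:basis} with coefficients in $\sO_{F'}$, such that
\begin{equation}\label{eq:conditions}
P(z+T)\,\Phi_z(T)\,\mathbf{y}\in T^nF'[[T]]\qquad\text{for all }z\in Z,\ \mathbf{y}\in V_z .
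\end{equation}
These are $n_1=r(2r+1)nX$ linear equations in $n_2=(r+1)(2rn-1)X$ unknowns, and $n_1/(n_2-n_1)\to2r+1$ as $n\to\infty$. Their coefficients have size $O(nH)$, since the bases of the $V_z$ do not depend on $n$.

By Siegel's lemma \cite[Chapter I]{Lang}, a system with coefficients in $\sO_{F'}$ whose conjugates are bounded by $M\geq1$ has a non-zero solution in $\sO_{F'}$ whose conjugates are bounded by $c\,(c\,n_2M)^{n_1/(n_2-n_1)}$, where $c$ depends only on $F'$. For large $n$ we thus find $P$ with coefficients of size $O(nH)$.

Put $f:=P\,\mathbf{G}$. By \eqref{eq:conditions} it is analytic on $W_\phi$ and vanishes to order at least $n$ at each point of $Z$. Outside the residue discs which meet $Z$ we have $|P_i|\leq1$. So $|f|=O(1)$ on $W_\phi\setminus U_\phi$, and Lemma \ref{lem:Schwarz} gives
\begin{equation}\label{eq:small}
\|f\|=O\bigl(R^{-nX/(2Y)}\bigr).
\end{equation}

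\emph{Step 4: A small rational function.} Define $P^{(0)}:=P$ and $P^{(i+1)}:=\partial P^{(i)}+P^{(i)}\cA$. Then $\partial^i(P\mathbf{m})=P^{(i)}\mathbf{m}$ and $\partial^if=P^{(i)}\mathbf{G}$. Let $\nu\leq r+1$ be the rank of the differential module generated by $P\mathbf{m}$. The matrix with rows $P^{(0)},\dots,P^{(\nu-1)}$ has rank $\nu$. By Proposition \ref{prop:socle} its row space contains $(1,0,\dots,0)$. Hence every $\nu\times\nu$ minor which omits the first column vanishes, and some minor $\Delta\in F'(E)$ which contains the first column is non-zero.

It follows that $\Delta$ does not change if we replace its first column by $(\partial^if)_{0\leq i<\nu}$. The other entries have Gauss norm $O(1)$. So \eqref{eq:small} gives
\[
\|\Delta\|=O\bigl(R^{-nX/(2Y)}\bigr).
\]

\emph{Step 5: Conclusion.} The poles of $\Delta$ in $U_\phi$ lie in $Z$ and have order $O(n)$. The other poles come from $\cA$, and their total order is bounded independently of $n$. Hence $\sum_{z\in Z}\ord_z\Delta$ is bounded above independently of $n$, and there is $z\in Z$ with $\ord_z\Delta\leq n$. The first non-zero coefficient $\delta\in F'$ of $\Delta(z+T)$ then has size $O(nH)$, by Steps 2 and 3. From Lemma \ref{lem:leading} and \eqref{eq:Liouville} we obtain
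\[
-O\bigl(g(F')\,nH\bigr)\leq\log|\delta|\leq-\frac{nX\log R}{2Y}+O(nH).
\]
Thus $X=O(g(F')YH)$. This contradicts the hypothesis if $C$ is large enough.
\end{proof}

We apply the theorem in the following towers.

\begin{lemma}\label{lem:towers}
Let $\Sigma$ be $E[p^\infty]$, or $E[\frl^\infty]$ for a prime $\frl$ above a split prime $\ell$. Then $g(F')$ is bounded for the finite subextensions $F'$ of $F(\Sigma)/F$. Moreover there is $c>0$ such that $[F_p(u):F_p]\geq cN$ for all $u\in\Sigma$ of order $N$.
\end{lemma}

\begin{proof}
Both statements follow if the image of $G_{F_p}$ is open in $\operatorname{Aut}_{\sO_K}(\Sigma)$, which is $(\sO_K\otimes\Z_p)^\times$ or $\Z_\ell^\times$. In the second case the image is infinite, because $E$ has finite torsion over any $p$-adic field. So it is open. In the first case the inertia group has open image in $\sO_\frp^\times$ by Lubin--Tate theory. If $p$ splits, the inertia group acts trivially on $E[\overline{\frp}{}^\infty]$, and we use in addition the second case with $\frl=\overline{\frp}$.
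\end{proof}

The field $F(E[p^\infty])$ contains $K(p^\infty)$ and $\mu_{p^\infty}$, so the next statement implies Theorem C.

\begin{corollary}\label{cor:polylog}
Let $M,k,d\geq1$. For all but finitely many $u\in E[Mp^\infty]\cap U$, the numbers $\ep_{-a,b}(u)$ with $1\leq a\leq k$ and $0\leq b\leq k$ satisfy no non-trivial polynomial relation of degree $\leq d$ over $F(E[p^\infty])$.
\end{corollary}

\begin{proof}
We may assume $E[M]\subset E(F)$. Apply Theorem \ref{thm:independence} with $s=1$ and $\phi_1=\mathrm{id}$, and use Lemma \ref{lem:towers}.
\end{proof}

\part{Values of $p$-adic $L$-functions of Hecke characters}

We express the $p$-adic $L$-values through the numbers $\ep_{a,b}$. The number of terms in this expression grows with the conductor. We reduce it by a Galois average, and then bring the remaining terms within reach of Theorem \ref{thm:independence}.

\section{Hecke $L$-values, complex and $p$-adic}

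Fix an auxiliary prime $\frqq\nmid6p$ of $K$. Let $\chi$ be a Hecke character of type $(\alpha,\beta)$ with $\beta\geq0$, and let $\frmm$ be the least common multiple of $\frqq$ and the conductor of $\chi$. There is a character $\varepsilon$ of $(\sO_K/\frmm)^\times$ with
\[
\chi((\lambda))=\varepsilon(\lambda)\lambda^{-\alpha}\overline{\lambda}{}^{\beta}
\]
for $\lambda$ prime to $\frmm$. Let $L_\frmm(\chi,s)=\sum_{(\fra,\frmm)=1}\chi(\fra)\Nm\fra^{-s}$. For $\alpha\geq1$ the normalized critical value is the algebraic number
\[
L^*(\chi):=(\alpha-1)!\,\Bigl(\frac{2\pi}{\sqrt{|d_K|}}\Bigr)^{\beta}\Bigl(1-\frac{\chi(\frp^{-1})}{\Nm\frp}\Bigr)\frac{L_\frmm(\chi,0)}{\Omega^{\alpha+\beta}},
\]
where $\chi(\frp^{-1}):=0$ if $\frp\mid\frmm$.

Let $h$ be the class number of $K$ and $w_K:=\#\sO_K^\times$. Define a Hecke character $\varphi$ of conductor $1$ and type $(hw_K,0)$ by $\varphi(\fra):=\lambda^{-w_K}$, where $\fra^h=(\lambda)$. As $p$-adic characters, the $\varphi^{n!}$ tend to $1$.

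\begin{definition}\label{def:Lp}
For any $\alpha\in\Z$ the \emph{normalized $p$-adic $L$-value} of $\chi$ is
\[
\cL_p(\chi):=\lim_{n\to\infty}\bigl(\Omega_p^{hw_K}\varphi(\frmm)\bigr)^{-n!}\,L^*(\chi\varphi^{n!}).
\]
\end{definition}

\begin{remark}
A $p$-adic $L$-function is continuous in the character. Hence, whenever one of the functions of \cite{Katz}, \cite{ST} or \cite{KS} is defined at $\chi$, its interpolation formula identifies its value with $\cL_p(\chi)$, up to the $p$-adic period and explicit algebraic factors. The term $\varphi(\frmm)^{-n!}$ accounts for the variation of the local factor at $\frp$. The definition above has the advantage of being the same for all $p$ and all $\beta$. The prime $\frqq$ only affects one Euler factor.
\end{remark}

Choose integral ideals $\fra_1=\sO_K,\fra_2,\dots,\fra_h$, prime to $\frmm\frp$, which represent the class group. Choose a set $\cX$ of representatives of $(\sO_K/\frmm)^\times$ modulo $\sO_K^\times$; this group acts freely because $\frqq\nmid6$. Finally, choose $\rho\in K$ such that the point $u=\Omega\rho$ has annihilator $\frmm$. Then $\frc:=\rho\frmm$ is integral and prime to $\frmm$.

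\begin{proposition}\label{prop:formula}
The limit in Definition \ref{def:Lp} exists, and
\begin{equation}\label{eq:formula}
\cL_p(\chi)=(-1)^{\alpha+\beta-1}\beta!\,\chi(\frc)\rho^{\alpha}\overline{\rho}{}^{-\beta}\sum_{i=1}^h\sum_{t\in\cX}\sum_{\tau\in E[\fra_i]}\chi(\fra_i)\,\varepsilon(t)\,\ep_{\alpha-1,\beta}(tu+\tau).
\end{equation}
For $\alpha\geq1$ one has $\cL_p(\chi)=L^*(\chi)$.
\end{proposition}

\begin{proof}
Let first $\alpha\geq1$. We have $tu+\fra_i^{-1}\Lambda=u\,(t+\frmm\fra_i^{-1}\frc^{-1})$. As $i$ and $t$ vary and $\lambda$ runs through $t+\frmm\fra_i^{-1}\frc^{-1}$, the ideal $\lambda\fra_i\frc$ runs once through the integral ideals prime to $\frmm$. So if we put $e_{\alpha-1,\beta}$ in place of $\ep_{\alpha-1,\beta}$, then by \eqref{eq:EK} the right hand side of \eqref{eq:formula} becomes
\[
(\alpha-1)!\,\Omega^{-\alpha}(\overline{\Omega}/A)^{\beta}L_\frmm(\chi,0),
\]
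and $\overline{\Omega}/A=2\pi/(\sqrt{|d_K|}\,\Omega)$.

By Proposition \ref{prop:padicEK}(1) it remains to subtract the average over $E[\frp]$. If $\frp\nmid\frmm$, this average is the same sum for the representatives $\fra_i\frp$, multiplied by $\chi(\frp^{-1})/q$. If $\frp\mid\frmm$, the averaged function of $tu$ depends only on $t$ modulo $\frmm\frp^{-1}$. Its contribution vanishes, because $\varepsilon$ is primitive at $\frp$. In both cases the right hand side of \eqref{eq:formula} is $L^*(\chi)$.

For general $\alpha$ we apply this to $\chi\varphi^{n!}$, which has the same $\frmm$ and $\varepsilon$. We have $\varphi(\frc)\rho^{hw_K}=\varphi(\frmm)$ and $\varphi(\fra_i)^{n!}\to1$. The formula now follows from Proposition \ref{prop:padicEK}(4).
\end{proof}

\section{The main result}

Let $\frl\neq\frqq$ be a prime of $K$ above a split prime $\ell$. We allow $\ell=p$, and we identify $\sO_\frl$ with $\Z_\ell$. Let $K_\infty/K$ be the $\Z_\ell$-extension unramified outside $\frl$, and $\Gamma$ its Galois group. We view a character $\xi$ of $\Gamma$ of finite order as a Hecke character through the Artin map $\fra\mapsto[\fra]\in\Gamma$, which sends primes to arithmetic Frobenius elements. If $K_\xi$ is the field cut out by $\xi$, we choose $\theta\in K_\xi$ such that
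\[
\frg(\xi):=\sum_{\sigma\in\Gal(K_\xi/K)}\xi(\sigma)\,\sigma(\theta)\neq0 .
\]
This number is unique up to a factor in $K(\mu_{\ell^\infty})^\times$.

\begin{theorem}\label{thm:main}
Let $p$ be any prime, $\chi$ a Hecke character of type $(\alpha,\beta)$ with $\alpha\leq0\leq\beta$, and $F$ a number field. For all but finitely many characters $\xi$ of $\Gamma$ of finite order one has
\[
\cL_p(\chi\xi)\notin\frg(\xi)\,F(\mu_{\ell^\infty}).
\]
If $\ell=p$, then $\cL_p(\chi\xi)\notin F\cdot K(p^\infty)$ for all but finitely many $\xi$.
\end{theorem}

\begin{theorem}\label{thm:levels}
Let $p$, $\chi$ and $F$ be as in Theorem \ref{thm:main}. For every sufficiently large $n$ there is a ray class character $\xi$ of conductor $\frp^n$ with $\cL_p(\chi\xi)\notin F\cdot K(p^\infty)$.
\end{theorem}

For example, let $\psi$ be the Hecke character of an elliptic curve over $\Q$ with complex multiplication by $K$. The character $\overline{\psi}\,\Nm^{-m}$ has type $(m,1-m)$. So the theorems apply to the twisted $p$-adic $L$-values of this curve at every integer $m\leq0$, whatever its reduction at $p$.

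\section{Replacing $\ell$-adic units by small endomorphisms}

\begin{lemma}\label{lem:multipliers}
Let $\eta_1,\dots,\eta_s\in\sO_\frl^\times$ be algebraic over $K$, and let $f$ be the degree of $M:=K(\eta_1,\dots,\eta_s)$ over $K$. For every $n\geq1$ there are $t\in\sO_\frl^\times$ and $\gamma_j\in\sO_K$ with
\[
\gamma_j\equiv t\eta_j\bmod\frl^n,\qquad\Nm\gamma_j=O\bigl(\ell^{\,n(1-1/f)}\bigr),
\]
where the constant does not depend on $n$.
\end{lemma}

\begin{proof}
The inclusion $M\subset K_\frl$ defines a prime $\frL$ of $M$ with $M_\frL=K_\frl$. So $\frl\sO_M=\frL\frL'$, where $\frL'$ is prime to $\frL$ and has norm $\ell^{f-1}$. After multiplying all $\eta_j$ by one $\frL$-unit of $M$, we may assume that they lie in $\sO_M$.

Choose $n'\geq n$, with $n'-n$ bounded, such that $\frL'^{\,n'}$ is principal. By Dirichlet's unit theorem it has a generator $t$ all of whose conjugates are $O(\ell^{\,n(f-1)/(2f)})$. Put $\gamma_j:=\operatorname{Tr}_{M/K}(t\eta_j)$. This satisfies the bound. The trace is the sum of the local traces at the primes above $\frl$. The one at $\frL$ is $t\eta_j$, and the others are divisible by $\frl^n$.
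\end{proof}

For admissible $F$ we put
\[
F_\infty:=F(E[\frl^\infty])\quad\text{if }\ell\neq p,\qquad F_\infty:=F(E[p^\infty])\quad\text{if }\ell=p .
\]

\begin{proposition}\label{prop:short}
Let $\eta_1,\dots,\eta_s\in\sO_\frl^\times$ be algebraic, with $\eta_j/\eta_{j'}\notin K$ for $j\neq j'$. Let $V$ be a finite set of torsion points, stable under translation by $E[\frp]$, with $V+E[\frl^\infty]\subset U$. Let $a\geq1$ and $b\geq0$. Then all but finitely many $u\in E[\frl^\infty]$ have the following property. If $c_1,\dots,c_s\colon V\to F_\infty$ are functions which are not all invariant under translation by $E[\frp]$, then
\[
\sum_{j=1}^s\sum_{v\in V}c_j(v)\,\ep_{-a,b}(v+\eta_ju)\notin F_\infty .
\]
\end{proposition}

\begin{proof}
We may assume $V\subset E(F)$. Remove one point from each $E[\frp]$-coset in $V$ and call the remaining set $V'$. By Proposition \ref{prop:padicEK}(2) we may assume that the $c_j$ are supported on $V'$ and not all zero.

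Let $u$ have order $\ell^n$. Take $t$ and $\gamma_j$ from Lemma \ref{lem:multipliers} and put $u':=t^{-1}u$. Then
\[
v+\eta_ju=\phi_{j,v}(u'),\qquad\text{where }\phi_{j,v}(z):=v+\gamma_jz .
\]
We claim that the maps $\phi_{j,v}$ with $v\in V'$ are independent if $n$ is large.

The translates of $\cD$ by the points $-v$ with $v\in V'$ are linearly independent. A non-trivial relation therefore has the form $\sum_j[\gamma_j]^*\cD_j=0$, with divisors $\cD_j$ which are not all zero and are supported on a fixed finite group. The Pontryagin dual of $E(\C)$ is an invertible $\sO_K$-module, which we identify with a lattice $\Lambda^*\subset K$. Taking Fourier transforms gives
\[
\sum_j\Nm\gamma_j\cdot\widehat{\cD}_j(\lambda/\gamma_j)=0\qquad\text{for all }\lambda\in\Lambda^*,
\]
where $\widehat{\cD}_j$ is extended by zero outside $\Lambda^*$.

Among the $j$ with $\cD_j\neq0$ take one with $\Nm\gamma_j$ minimal. The function $\widehat{\cD}_j$ is periodic under a fixed sublattice. So $\widehat{\cD}_j(\lambda_0)\neq0$ for some $\lambda_0\neq0$ of bounded absolute value. The relation at $\lambda=\gamma_j\lambda_0$ shows that $\gamma_j\lambda_0=\gamma_{j'}\lambda_1$ for some $\lambda_1\in\Lambda^*$ and some $j'\neq j$ with $\cD_{j'}\neq0$. By minimality $\Nm\lambda_1\leq\Nm\lambda_0$. Hence $\gamma_j/\gamma_{j'}$ lies in a finite subset of $K$ which does not depend on $n$. But it is congruent to $\eta_j/\eta_{j'}\notin K$ modulo $\frl^n$. This is impossible for large $n$, and the claim follows.

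We apply Theorem \ref{thm:independence} with $d=1$ to the maps $\phi_{j,v}$ and the point $u'$. The number of maps is fixed, $Y=O(\ell^{\,n(1-1/f)})$, and we can take $N=O(\ell^n)$. By Lemma \ref{lem:towers} we have $[F_p(u'):F_p]\gg\ell^n$, and $g(F')$ is bounded for finite $F'\subset F_\infty$. As $\ell^{n/f}/n\to\infty$, the hypothesis holds for large $n$ and all such $F'$ with $u'\in E(F')$. So $1$ and the numbers $\ep_{-a,b}(v+\eta_ju)$ with $v\in V'$ are linearly independent over $F_\infty$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:levels}}

In this section we abbreviate $e:=\ep_{\alpha-1,\beta}$. Note that $\alpha-1\leq-1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: Set-up.} The Artin map on principal ideals extends to a continuous homomorphism $\Z_\ell^\times\to\Gamma$, $t\mapsto[t]$. Its image is open, and its kernel is the group $\mu$ of roots of unity in $\Z_\ell^\times$. For admissible $F$ let $\kappa$ and $\cyc$ be the characters $G_F\to\Z_\ell^\times$ which give the action on $E[\frl^\infty]$ and on $\mu_{\ell^\infty}$. The theory of complex multiplication \cite[II.1]{dS} gives
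\begin{equation}\label{eq:CM}
\sigma|_{K_\infty}=[\kappa(\sigma)]\qquad\text{for }\sigma\in G_F .
\end{equation}
In particular $FK_\infty\subset F_\infty$.

Write the modulus of $\chi$ as $\frf\frl^{n_0}$ with $\frl\nmid\frf$, so that $\frqq\mid\frf$. Choose the $\fra_i$ prime to $\frf\frl\frp$ and let $\fra$ be their product. Enlarging $F$ only strengthens the statement. So we assume that $F$ is admissible, contains the values of $\chi$, and satisfies $E[\frf\fra\frl^{n_0+2}]\subset E(F)$. The group $\cyc(G_{F_p})$ is open. After adjoining $\mu_{\ell^c}$ for a large $c\geq2$ we therefore have
\begin{equation}\label{eq:cyc}
\cyc(G_F)=\cyc(G_{F_p})=1+\ell^c\Z_\ell .
\end{equation}

Let $\xi$ have conductor $\frl^n$ with $n\geq n_0+c+2$. Then $\chi\xi$ has modulus $\frf\frl^n$. Write the point in Proposition \ref{prop:formula} as $u=u_\frf+u_\frl$, with $u_\frf\in E[\frf]$ and $u_\frl$ of order $\ell^n$. Let $\mu'\ni1$ be a set of representatives of $\mu/\sO_K^\times$, and put $\cX':=\mu'(1+2\ell\Z_\ell)$. We take for $\cX$ the product of $(\sO_K/\frf)^\times$ and the image of $\cX'$ modulo $\ell^n$. By \eqref{eq:formula}, the value $\cL_p(\chi\xi)$ is the product of an element of $F(\mu_{\ell^\infty})^\times$ and
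\[
S(\xi):=\sum_{i=1}^h\sum_{(t',t)\in\cX}\sum_{\tau\in E[\fra_i]}\xi([\fra_i][t])\,\chi(\fra_i)\,\varepsilon(t',t)\,e(t'u_\frf+tu_\frl+\tau).
\]
Here $\varepsilon$ is the character attached to $\chi$.

\emph{Step 2: The Galois average.} Let $\sigma\in G_{F_p}$. It fixes $u_\frf$ and the points $\tau$, and multiplies $u_\frl$ by $\kappa(\sigma)\equiv1\bmod\ell^{n_0+2}$. Multiplication by $\kappa(\sigma)$ preserves $\cX$ and $\varepsilon$. So Proposition \ref{prop:padicEK}(3) and \eqref{eq:CM} give
\begin{equation}\label{eq:Galois}
\Psi(\sigma):=\sigma\bigl(\xi(\sigma)S(\xi)\bigr)=S\bigl(\xi^{\cyc(\sigma)}\bigr).
\end{equation}
Let $\overline{S}$ be the mean of $\Psi$ over $G_{F_p}$. By \eqref{eq:cyc} it is the mean of $S(\xi^m)$ over $m\in1+\ell^c\Z_\ell$.

Suppose that one of the assertions of the theorem fails for $\xi$. We claim that then $\overline{S}\in F_\infty$. If $\ell=p$, we have $S(\xi)\in F_\infty$, and the claim is clear from \eqref{eq:Galois}.

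If $\ell\neq p$, we have $S(\xi)\in\frg(\xi)F(\mu_{\ell^\infty})$. So $S(\xi)$ is algebraic, and the definition of $\Psi$ makes sense on all of $G_F$. For $\sigma_0\in\ker(\cyc)$ we have $\sigma_0S(\xi)=\xi(\sigma_0)^{-1}S(\xi)$, hence $\Psi(\sigma\sigma_0)=\Psi(\sigma)$. Thus $\Psi$ factors through $\cyc$, and by \eqref{eq:cyc} the number $\overline{S}$ is also its mean over $G_F$. If $\sigma_1\in G_F$ satisfies $\xi(\sigma_1)=1$, then $\sigma_1\Psi(\sigma)=\Psi(\sigma_1\sigma)$, and so $\sigma_1$ fixes $\overline{S}$. This shows $\overline{S}\in FK_\infty\subset F_\infty$.

\emph{Step 3: The average is a short sum.} For $\zeta\in\mu_{\ell^\infty}$ the mean of $\zeta^m$ over $m\in1+\ell^c\Z_\ell$ is $\zeta$ if $\zeta^{\ell^c}=1$, and $0$ otherwise. The kernel of $\xi^{\ell^c}$ is $[1+\ell^{n-c}\Z_\ell]$. Let $\mathscr{J}$ be the set of pairs $(i,\eta)$ with $\eta\in\cX'$ and $[\fra_i][\eta]=1$. It is finite, does not depend on $\xi$, and contains $(1,1)$. The terms which survive the average are those with $t=\eta(1+t'')$, where $(i,\eta)\in\mathscr{J}$ and $t''\in\ell^{n-c}\Z/\ell^n\Z$. Hence
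\begin{equation}\label{eq:short}
\overline{S}=\sum_{(i,\eta)\in\mathscr{J}}\ \sum_{t',t'',\tau}\xi([1+t''])\,\chi(\fra_i)\,\varepsilon(t',\eta)\;e\bigl((t'u_\frf+\tau+\eta t''u_\frl)+\eta u_\frl\bigr).
\end{equation}

We check the hypotheses of Proposition \ref{prop:short}. Write $\fra_i^h=(\lambda_i)$. For $(i,\eta)\in\mathscr{J}$ we have $\lambda_i\eta^h\in\mu$, so $\eta$ is algebraic. Let $(i',\eta')\in\mathscr{J}$ be a pair with $\eta/\eta'\in K$. Then $(\eta/\eta')^h\lambda_i/\lambda_{i'}$ is a root of unity, so $(\eta/\eta')\fra_i=\fra_{i'}$. This forces $i=i'$ and $\eta/\eta'\in\sO_K^\times$, hence $\eta=\eta'$.

Let $V$ be the set of points of $E[\frf\fra\frp\frl^c]$ with non-zero $\frqq$-primary component. It is stable under $E[\frp]$, and $V+E[\frl^\infty]\subset U$. For fixed $(i,\eta)$, the points $t'u_\frf+\tau+\eta t''u_\frl$ lie in $V$ and are pairwise distinct. So the coefficients in \eqref{eq:short} define a non-zero function $c_{i,\eta}\colon V\to F$.

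If $\frp\nmid\frf\frl$, the support of $c_{i,\eta}$ meets each $E[\frp]$-coset at most once. If $\frp\mid\frf\frl$, its sum over each coset is zero, because $\varepsilon$ is primitive at $\frp$ when $\frp\mid\frf$, and $\xi$ has conductor $\frp^n$ when $\frp=\frl$. In either case $c_{i,\eta}$ is not invariant under $E[\frp]$.

Proposition \ref{prop:short}, applied to $u_\frl$, now gives $\overline{S}\notin F_\infty$ as soon as $n$ exceeds a bound which does not depend on $\xi$. By Step 2 the theorem holds for all such $\xi$, and only finitely many $\xi$ remain.
\end{proof}

\begin{remark}
If $\chi$ is critical, then \eqref{eq:Galois} holds for all $\sigma\in G_F$, by Proposition \ref{prop:padicEK}(3). For $F$ large enough this gives the statement $\cL_p(\chi\xi)\in\frg(\xi)F(\mu_{\ell^\infty})$ of the introduction.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:levels}]
Write the modulus of $\chi$ as $\frf\frp^{n_0}$ with $\frp\nmid\frf$. Let $\mathrm{Cl}_n$ be the ray class group modulo $\frp^n$. We enlarge $F$ so that it is admissible, contains the values of $\chi$, satisfies $E[\frf]\subset E(F)$, and so that the characters of all $\mathrm{Cl}_n$ take values in $F(\mu_{p^\infty})$. Put $F_\infty:=F(E[p^\infty])$.

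Let $n>n_0+1$ be so large that $\sO_K^\times$ injects into $(\sO_K/\frp^{n-1})^\times$. We use Proposition \ref{prop:formula} for the modulus $\frf\frp^n$, with $u=u_\frf+u_\frp$. For $\cX$ we take the product of $(\sO_K/\frf)^\times$ and a set of representatives of $(\sO_K/\frp^n)^\times/\sO_K^\times$ which contains $1+\frp^{n-1}$.

The sum of the characters of conductor $\frp^n$, as a function on $\mathrm{Cl}_n$, is $\#\mathrm{Cl}_n\,(\mathbf{1}_n-q^{-1}\mathbf{1}_{n-1})$. Here $\mathbf{1}_m$ is the characteristic function of the kernel of $\mathrm{Cl}_n\to\mathrm{Cl}_m$. We insert this into the sum of the numbers $\xi(\frc)^{-1}\cL_p(\chi\xi)$ given by \eqref{eq:formula}. The term with $\mathbf{1}_{n-1}$ contributes sums of $e$ over $E[\frp]$-cosets, which vanish by Proposition \ref{prop:padicEK}(2). Up to a factor in $F^\times$ we are left with
\[
\overline{S}:=\sum_{t'\in(\sO_K/\frf)^\times}\varepsilon(t',1)\,e(t'u_\frf+u_\frp).
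\]
If all $\cL_p(\chi\xi)$ lie in $F_\infty$, then so does $\overline{S}$.

The translations $z\mapsto t'u_\frf+z$ are independent, because the corresponding divisors have disjoint supports. They map $u_\frp$ into $U$, because $\frqq\mid\frf$. The order of $u_\frp$ tends to infinity with $n$. Theorem \ref{thm:independence} and Lemma \ref{lem:towers} therefore show that $\overline{S}\notin F_\infty$ for all large $n$.
\end{proof}

\begin{thebibliography}{BKT10}

\bibitem[BK10]{BK} K.~Bannai and S.~Kobayashi, \emph{Algebraic theta functions and the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J. \textbf{153} (2010); arXiv:math/0610163.

\bibitem[BKT10]{BKT} K.~Bannai, S.~Kobayashi and T.~Tsuji, \emph{On the de Rham and $p$-adic realizations of the elliptic polylogarithm for CM elliptic curves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010); arXiv:0711.1701.

\bibitem[Bel07]{Bel} P.~Bel, \emph{Fonction z\^eta de Hurwitz $p$-adique et irrationalit\'e}, arXiv:0705.1430.

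\bibitem[Beu08]{Beu} F.~Beukers, \emph{Irrationality of some $p$-adic $L$-values}, Acta Math. Sin. (Engl. Ser.) \textbf{24} (2008).

\bibitem[Bom81]{Bom} E.~Bombieri, \emph{On $G$-functions}, in: Recent progress in analytic number theory, Vol.~2, Academic Press, 1981.

\bibitem[Bru67]{Bru} A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967).

\bibitem[Cal05]{Cal} F.~Calegari, \emph{Irrationality of certain $p$-adic periods for small $p$}, Int. Math. Res. Not. (2005).

\bibitem[dS87]{dS} E.~de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.

\bibitem[FW79]{FW} B.~Ferrero and L.~Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979).

\bibitem[Kat76]{Katz} N.~Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. \textbf{104} (1976).

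\bibitem[KP25]{KP} M.~Kawashima and A.~Po\"els, \emph{On the linear independence of $p$-adic polygamma values}, Mathematika \textbf{71} (2025).

\bibitem[KS26]{KS} G.~Kings and J.~Sprang, \emph{$p$-adic $L$-functions for Hecke characters of totally imaginary fields}, arXiv:2603.15446.

\bibitem[LS23]{LS} L.~Lai and J.~Sprang, \emph{Many $p$-adic odd zeta values are irrational}, arXiv:2306.10393.

\bibitem[Lam15]{Lam} J.~Lamplugh, \emph{An analogue of the Washington--Sinnott theorem for elliptic curves with complex multiplication I}, J. Lond. Math. Soc. \textbf{91} (2015).

\bibitem[Lan66]{Lang} S.~Lang, \emph{Introduction to transcendental numbers}, Addison-Wesley, 1966.

\bibitem[ST01]{ST} P.~Schneider and J.~Teitelbaum, \emph{$p$-adic Fourier theory}, Doc. Math. \textbf{6} (2001).

\bibitem[Shi89]{Shi} A.~B.~Shidlovskii, \emph{Transcendental numbers}, de Gruyter, 1989.

\bibitem[Sin87]{Sin} W.~Sinnott, \emph{On a theorem of L.~Washington}, Ast\'erisque \textbf{147--148} (1987).

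\bibitem[Spr20]{Spr} J.~Sprang, \emph{A linear independence result for $p$-adic $L$-values}, Duke Math. J. \textbf{169} (2020).

\end{thebibliography}
\end{document}
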